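# Nonholonomic constraints from the Navier–Stokes equations, and a Lorenz attractor for the hydrodynamic Chaplygin sleigh

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body with long, narrow, flat fins moves freely in a three-dimensional viscous fluid with Navier slip. No constraint is imposed on the body. We prove that, in an explicit joint limit of small viscosity and slender fins, every Leray solution with well-prepared data converges to a solution of the nonholonomic Kirchhoff equations proposed by Fedorov and García-Naranjo. We find the exact exponents of the span at which the Suslov and Chaplygin constraints appear. We give bodies and initial data for which potential theory converges to Kozlov's vakonomic equations while the Navier–Stokes motion converges to the nonholonomic ones. Finally, we prove that a three-dimensional sleigh obtained in this way has a robust Lorenz attractor on every positive energy level.

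## 1. Introduction

Fedorov and García-Naranjo [FG] model an underwater body with a large fin by adding a velocity constraint and a Lagrange–d'Alembert reaction to Kirchhoff's equations. They point out a competing model. If the fin is represented by a large added mass, Kirchhoff's equations converge to *vakonomic* equations (Kozlov [K]), which have the same constraint but different solutions. They adopt the nonholonomic model in the belief that it approximates the actual motion, solve its planar case, and propose the study of higher dimensions.

This leaves two questions. Does the nonholonomic model follow from the equations of the fluid? What can its three-dimensional dynamics be?

### Previous results

*Realization of constraints.* In finite dimensions, a postulated anisotropic friction force yields the nonholonomic equations when its coefficient tends to infinity. The question goes back to Carathéodory, and the theorem is due to Fufaev, Brendelev and Karapetyan; see [K, E]. For fins, Tallapragada and Kelly [TK] interpret the Kutta condition as a nonholonomic constraint in a vortex model. Ardister et al. [AGFY] compare a constrained model with Navier–Stokes simulations.

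*Fluid–body limits.* Planas and Sueur [PS] proved the inviscid limit for a smooth body of fixed shape with Navier slip. For irrotational data their limit is the unconstrained Kirchhoff system. Obstacles and bodies that shrink as the viscosity vanishes are treated in [ILN, Y].

*Dynamics.* The planar sleigh is integrable, also with circulation [FG, FGV]. Strange attractors in energy-conserving nonholonomic rigid bodies have been studied numerically since Borisov and Mamaev [BM]. For Lorenz-like ones see [GG, GGKK].

### What is new

1. Theorem 1 derives the nonholonomic equations from the Navier–Stokes equations, with a rate and sharp thresholds. It covers the planar sleigh, the three-dimensional sleigh and the Suslov system of [FG].
2. Theorem 2 decides between the two models in a regime where the added mass of the fin and its chord Reynolds number both tend to infinity.
3. Theorem 3 gives a robust Lorenz attractor for one of the limit systems.

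To my knowledge, no nonholonomic constraint on a body has previously been derived from the fluid equations. I also know of no earlier proof of a Lorenz attractor in an energy-conserving nonholonomic rigid body.

The derivation assumes blades of zero thickness, with dimensions that are powers of the viscosity, and an arbitrary fixed positive slip length. It does not cover the no-slip condition, for which the inviscid limit is a difficult problem even without fins.

The proof uses the relative energy method, as in [PS], and a cut-off vector potential, as in [ILN]. The new mechanism is the following. Viscous dissipation controls the forbidden velocities of the body, and therefore the work of the Lagrange multiplier. The permitted velocities, in contrast, can be accommodated by a flow with negligible energy and dissipation.

## 2. Setting and results

### 2.1 The nonholonomic model

We work in the body frame, with fluid density 1. A body velocity $\xi=(\omega,V)\in\mathbb R^6$ is identified with the field $\xi(x)=V+\omega\times x$. We write $\omega_\xi$ for its angular part. Put
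$$[\xi,\xi']=(\omega\times\omega',\ \omega\times V'-\omega'\times V),\qquad \operatorname{ad}^*_\xi(k,p)=(k\times\omega+p\times V,\ p\times\omega),$$
so that $\operatorname{ad}^*_\xi\mu\cdot\xi'=\mu\cdot[\xi,\xi']$.

The *hull* $K$ is the closure of a bounded smooth domain with connected complement $\Omega_0$. The inertia tensor $\mathbb I_B$ of the body is a fixed positive definite matrix. The normal $N$ always points out of the fluid.

Let $\varphi_\xi$ be the decaying harmonic function in $\Omega_0$ with $\partial_N\varphi_\xi=\xi\cdot N$, and put $P_\xi=\nabla\varphi_\xi$. The total flux vanishes, so $\nabla^k\varphi_\xi=O(|x|^{-2-k})$. Define
$$\mathbb I_F\xi\cdot\xi'=\int_{\Omega_0}P_\xi\cdot P_{\xi'},\qquad \mathbb I=\mathbb I_B+\mathbb I_F .$$
For a subspace $\mathfrak d\subset\mathbb R^6$, the model of [FG] is
$$\mathbb I\dot\eta=\operatorname{ad}^*_\eta\mathbb I\eta+\lambda,\qquad \eta\in\mathfrak d,\quad\lambda\in\mathfrak d^\perp. \tag{1}$$
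It conserves $\mathbb I\eta\cdot\eta$. Hence $\eta$, $\dot\eta$ and $\lambda$ are bounded for all time.

### 2.2 The fins

Fix finitely many distinct lines $x_j(s)=x_j^0+s\tau_j$, with $|\tau_j|=1$. We use the axial coordinate $s$ and the distance $r$ from the line in question. Fix $r_0,s_0>0$ so that the tubes
$$T_j=\{r<r_0,\ |s|>s_0\}$$
are pairwise disjoint and at positive distance from $K$.

Let $\nu$ be the viscosity. For fixed exponents $a,b_j>0$ set
$$c=\nu^a,\qquad R_j=\nu^{-b_j},$$
and choose any $L_j\in[s_0+2,R_j/2]$. Fin $j$ is a union of closed flat pieces with a fixed unit normal $n_j$. There is one piece centred at $x_j(s_i)$ for each $s_i\in4c\mathbb Z$ with $L_j\le|s_i|\le R_j$. We allow two kinds of fin.

* **Ribbon.** Here $n_j\perp\tau_j$, and the pieces are the rectangles $|s-s_i|\le2c$, $r\le c$. They join into two straight wings of chord $2c$.
* **Comb.** Here $n_j=\tau_j$, and the pieces are discs of radius $c$.

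The fins are massless and move rigidly with the hull, as if mounted on shafts of zero thickness. Let $\Sigma$ be their union and put $\Omega=\Omega_0\setminus\Sigma$. Let $\Gamma$ consist of $\partial K$ and both faces of $\Sigma$.

The normal velocity of the body along axis $j$ is $n_j\cdot\xi(x_j(s))=f_j(\xi)+s\,g_j(\xi)$, where
$$f_j(\xi)=n_j\cdot(V+\omega\times x_j^0),\qquad g_j(\xi)=\omega\cdot(\tau_j\times n_j).$$
For a comb, $g_j=0$.

### 2.3 The fluid–body system

Fix $\alpha\ge0$. Write $Du$ for the symmetric gradient and $\sigma=2\nu Du-\pi\,\mathrm{Id}$. The equations are
$$\begin{aligned}
&\partial_tu+((u-\xi)\cdot\nabla)u+\omega_\xi\times u+\nabla\pi=\nu\Delta u,\quad \operatorname{div}u=0&&\text{in }\Omega,\\
&(u-\xi)\cdot N=0,\qquad (Du\,N)_{\rm tan}=-\alpha(u-\xi)_{\rm tan}&&\text{on }\Gamma,\\
&\mathbb I_B\dot\xi=\operatorname{ad}^*_\xi\mathbb I_B\xi-\int_\Gamma(x\times\sigma N,\ \sigma N).
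\end{aligned}\tag{2}$$

We use the weak formulation of [PS]. For $U=(u,\xi)$ and $\Phi=(v,\eta)$ in $\mathcal H=L^2(\Omega)^3\times\mathbb R^6$, put
$$(U,\Phi)=\int_\Omega u\cdot v+\mathbb I_B\xi\cdot\eta,\qquad \|U\|^2=(U,U).$$
Let $\mathcal V$ consist of the pairs with $u\in H^1(\Omega)$, $\operatorname{div}u=0$ and $(u-\xi)\cdot N=0$ on $\Gamma$. Tangential velocities may jump across a blade. Let $\mathcal T=\{(v,\eta)\in\mathcal V:|x|\nabla v\in L^2\}$. Define
$$\mathcal A(U,\Phi)=2\nu\int_\Omega Du:Dv+2\alpha\nu\int_\Gamma(u-\xi)\cdot(v-\eta),$$
$$\mathcal B(U,\Phi)=\int_\Omega\big[((u-\xi)\cdot\nabla)v+\omega_\xi\times v\big]\cdot u+\operatorname{ad}^*_\xi\mathbb I_B\xi\cdot\eta .$$

A *Leray solution* with datum $U_0\in\mathcal H$ is a weakly continuous map $U:[0,\infty)\to\mathcal H$, belonging to $L^2(0,T;\mathcal V)$ for every $T$, such that for all $t$ and all $\Phi\in\mathcal T$,
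$$(U(t),\Phi)=(U_0,\Phi)+\int_0^t\big[\mathcal B(U,\Phi)-\mathcal A(U,\Phi)\big],\tag{3}$$
$$\tfrac12\|U(t)\|^2+\int_0^t\mathcal A(U,U)\le\tfrac12\|U_0\|^2.\tag{4}$$
Leray solutions exist for every datum (Lemma 4). We assume neither uniqueness nor regularity.

### 2.4 Results

**Theorem 1 (derivation of the constraint).** *Let $b=\max_jb_j$ and $a>\max(b+1,\,3b-1)$. Put*
$$\mathfrak d=\{\xi:\ g_j(\xi)=0\text{ whenever }b_j>\tfrac13,\quad f_j(\xi)=0\text{ whenever }b_j>1\},\tag{5}$$
*and let $\eta$ solve (1). For all small $\nu$, every Leray solution of (2) satisfies, for all $t\ge0$,*
$$\big\|U(t)-(P_{\eta(t)},\eta(t))\big\|^2+\int_0^t\mathcal A(U,U)\le Ce^{Ct}\Big(\big\|U_0-(P_{\eta(0)},\eta(0))\big\|^2+\varepsilon^2\Big).\tag{6}$$
*Here $\varepsilon^2=O(1/\log(1/\nu))$. If no $b_j$ equals $\frac13$ or $1$, then $\varepsilon=O(\nu^\gamma)$ for some $\gamma>0$. The constants depend only on the fixed data above and on a bound for $|\eta(0)|$.*

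Thus, if the data converge, the body velocity converges to the nonholonomic solution, the fluid converges to the potential flow of the hull, and the dissipated energy tends to zero. Section 5 supplies smooth data in $\mathcal V$ with initial error $O(\varepsilon)$.

For one ribbon along the $x_3$-axis with normal $e_2$, the limits are:

| Span $\nu^{-b}$ | Constraint | Limit system |
|---|---|---|
| $0<b\le1/3$ | none | Kirchhoff |
| $1/3<b\le1$ | $\omega_1=0$ | hydrodynamic Suslov problem |
| $b>1$ | $\omega_1=V_2=0$ | sleigh whose planar motions are those of [FG] |

*Every finite system of constraints $A_i\cdot\omega+F_i\cdot V=0$ with $A_i\cdot F_i=0$ is realized by Theorem 1.* First discard redundant constraints. If $F_i\ne0$, use a comb with exponent greater than 1 on the line through $F_i\times A_i/|F_i|^2$ in the direction $F_i$. If $F_i=0$, use a ribbon with $\tau\times n\parallel A_i$ and exponent in $(\frac13,1)$.

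For the next theorem, suppose that $K$ and $\mathbb I_B$ are invariant under $x_3\mapsto-x_3$. Take one ribbon along the $x_3$-axis, with normal $e_2$ and $L=R/2$. By symmetry, the planar velocities $(\omega e_3,(V_1,V_2,0))$ are invariant under (1). On them, with $V_2=0$, equation (1) is the sleigh of [FG]:
$$\dot k=-V_1p_2,\qquad\dot p_1=\omega p_2,\qquad\dot p_2=-\omega p_1+\lambda,\qquad(k,p_1,p_2)=\mathbb I(\omega,V_1,0).\tag{7}$$
The *vakonomic* system is obtained by setting $\lambda=0$ and treating $p_2$ as an independent variable. Only $k$ and $p_1$ are then tied to $(\omega,V_1)$ by the last relation.

**Theorem 2 (nonholonomic versus vakonomic).** *In this setting let*
$$\tfrac12<a<1,\qquad1<b<\min(1+a,\ 4a-1).$$

*(i) For every solution $\eta$ of (7), estimate (6) holds for all mirror-symmetric Leray solutions, with $\varepsilon=O(\nu^\gamma)$ for some $\gamma>0$.*

*(ii) Suppose also that $b>2a$; for example, $a=2/3$ and $b=3/2$. Then the lateral added mass of the finned body tends to infinity. Fix a planar impulse $\mu_0=(k,p_1,p_2)$ with $(k,p_1)\ne0$. Start from the exact acyclic potential flow around the finned body with total impulse $\mu_0$. As $\nu\to0$, locally uniformly in time:*

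* *the body velocity given by Kirchhoff's equations for the finned body converges to that of the vakonomic solution with datum $\mu_0$;*
* *the body velocity of every mirror-symmetric Leray solution converges to the solution $\eta$ of (7) with the same initial $k$ and $p_1$.*

*The two limits differ unless $\mu_0=\mathbb I\eta(0)$ and $\lambda\equiv0$.*

In Theorem 2 the chord Reynolds number $c/\nu$ tends to infinity. No linear drag law and no Kutta condition is assumed.

Let $\mathcal M$ be the translational $3\times3$ block of $\mathbb I_F$.

**Theorem 3 (Lorenz attractor).** *Let $K$ be any hull for which $\mathcal M$ is not a multiple of the identity, such as a nonspherical ellipsoid. Place the origin in its interior. There are a unit vector $e$ and a positive mass density on $K$ such that (1), with $\mathfrak d=\{V\parallel e\}$, has a robustly transitive singular hyperbolic attractor on every positive energy level. In suitable coordinates it is the continuation of the classical Lorenz attractor. It persists for all nearby inertia tensors.*

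The constraint $V\parallel e$ is realized by two combs. By (6), the body velocity in (2) therefore follows any given orbit of this attractor, with error tending to zero, for times up to a small multiple of $\log(1/\nu)$.

Below, $\lesssim$ hides constants independent of $\nu$, $t$ and the Leray solution. We put $\ell=\log(1/\nu)$, which is comparable to $\log(1/c)$.

## 3. Weak solutions and relative energy

**Lemma 4.** *Leray solutions exist. In the symmetric setting, mirror-symmetric data have mirror-symmetric Leray solutions.*

*Proof.* This is the Leray–Hopf construction; we check that the slits cause no difficulty. Enclose each component of $\Sigma$ in a small box and cut the box along the plane of the blade. Up to a null set, $\Omega$ becomes a finite union of Lipschitz domains, one of them exterior. For fixed $\nu$, the Korn, Sobolev and trace inequalities, local compactness and integration by parts therefore hold on $\Omega$.

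For $U\in\mathcal V$ and $\Phi\in\mathcal T$,
$$\int_\Omega((u-\xi)\cdot\nabla)v\cdot v=0,\tag{8}$$
because $u-\xi$ is divergence free and tangent to $\Gamma$. A cutoff at infinity is harmless since $\xi(x)=O(|x|)$. Hence $\mathcal B(U,U)=0$ on $\mathcal T$. Also,
$$|\mathcal B(U,\Phi)|\le C_\nu\big(\|U\|^2+\|u\|_{L^4}^2\big)\|\Phi\|_{\mathcal T}.$$

Take Galerkin approximations from a sequence with dense span in $\mathcal T$. They satisfy the energy identity, so they are bounded in $L^\infty(0,T;\mathcal H)\cap L^2(0,T;\mathcal V)$. Consequently $u\otimes u$ is bounded in $L^{4/3}_tL^2_x$, and each Galerkin coefficient is equicontinuous. A subsequence converges weakly in $\mathcal H$, uniformly on bounded time intervals. By local compactness it converges strongly in $L^2_tL^2_{\rm loc}$. This gives (3), and lower semicontinuity gives (4).

For symmetric data use a basis of the symmetric subspace. All terms of (3) then vanish for antisymmetric test pairs. ∎

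For a $C^1$ path $\eta(t)$, write
$$\mathcal Lv=\partial_tv+((v-\eta)\cdot\nabla)v+\omega_\eta\times v .$$
We need Kirchhoff's classical formula in the form
$$\int_\Omega\mathcal LP_\eta\cdot w=(\mathbb I_F\dot\eta-\operatorname{ad}^*_\eta\mathbb I_F\eta)\cdot\zeta\qquad\text{for all }(w,\zeta)\in\mathcal V.\tag{9}$$

To verify it, write $P=P_\eta=\nabla\varphi$. Then $\mathcal LP=\nabla(\partial_t\varphi+\frac12|P|^2-\eta\cdot P)$. Integrate by parts; the two faces of each blade cancel. The term $\partial_t\varphi$ gives $\mathbb I_F\dot\eta\cdot\zeta$. The symmetric tensor $P\otimes P-\frac12|P|^2\mathrm{Id}$ is divergence free, so the remaining terms equal
$$\int_{\partial K}\big[(\eta\cdot N)(\zeta\cdot P)-(\zeta\cdot N)(\eta\cdot P)\big]=-\int_{\partial K}\varphi\,N\cdot\operatorname{curl}(\eta\times\zeta)=-\mathbb I_F\eta\cdot[\eta,\zeta].$$
Here we used Stokes' theorem and $\operatorname{curl}(\eta\times\zeta)=[\eta,\zeta]$.

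**Lemma 5.** *Let $\eta$ solve (1), and let $\Phi=(v,\eta)$ be a $C^1$ path in a finite-dimensional subspace of $\mathcal T$. For a Leray solution put $W=U-\Phi=(w,\zeta)$ and $W_0=U_0-\Phi(0)$. Then*
$$\tfrac12\|W(t)\|^2+\int_0^t\mathcal A(W,W)\le\tfrac12\|W_0\|^2-\int_0^t\Big[\lambda\cdot\zeta+\mathcal A(\Phi,W)+\int_\Omega(\mathcal Lv-\mathcal LP_\eta)\cdot w+\mathcal Q\Big],\tag{10}$$
*where*
$$\mathcal Q=\int_\Omega\big[((w-\zeta)\cdot\nabla)v+\omega_\zeta\times v\big]\cdot w-\operatorname{ad}^*_\eta\mathbb I_B\zeta\cdot\zeta .$$

*Proof.* Expand $\|U-\Phi\|^2$ and use (3), (4) and the product rule:
$$\tfrac12\|W(t)\|^2\le\tfrac12\|W_0\|^2-\int_0^t\big[\mathcal A(U,W)+(\dot\Phi,W)+\mathcal B(U,\Phi)\big].$$
By (8) and the antisymmetry of the bracket,
$$\mathcal B(U,\Phi)=\int_\Omega\big[((u-\xi)\cdot\nabla)v+\omega_\xi\times v\big]\cdot w-\operatorname{ad}^*_\eta\mathbb I_B\xi\cdot\zeta .$$
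Substituting $U=\Phi+W$ gives
$$(\dot\Phi,W)+\mathcal B(U,\Phi)=\int_\Omega\mathcal Lv\cdot w+(\mathbb I_B\dot\eta-\operatorname{ad}^*_\eta\mathbb I_B\eta)\cdot\zeta+\mathcal Q .$$
Now apply (9) and (1). ∎

## 4. Dissipation controls the normal velocity of a fin

Fix a fin and drop its index. Write $[w]^2=\|w\|_{L^2(\Omega)}^2+\|Dw\|_{L^2(\Omega)}^2$ and $T^\varrho=\{r<\varrho,\ |s|>s_0+1\}$.

**Lemma 6.** *For $w\in H^1(\Omega)$ and $2c\le\varrho\le r_0$,*
$$\int_{T^\varrho}|w|^2\lesssim\varrho^2\ell\,[w]^2,\qquad\int_{T^\varrho}\frac{|w|^2}{r+c}\lesssim\varrho\,\ell\,[w]^2.\tag{11}$$
*If $(w,\zeta)\in\mathcal V$, then*
$$R\,f(\zeta)^2+R^3g(\zeta)^2\lesssim\ell\,[w]^2.\tag{12}$$

*Proof.* Consider the cells $Q_i=\{r<2c,\ |s-s_i|<2c\}\subset T$, with $s_i\in4c\mathbb Z$. After dilation by $1/c$, the set $Q_i\setminus\Sigma$ has one of two fixed shapes, according to whether the cell contains a blade. Each shape is connected, and is the union of two Lipschitz half-cells and part of their interface. So the usual Korn, Poincaré and trace inequalities hold on it.

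*Step 1: a uniform Korn inequality.* We claim that
$$\|w\|_{H^1(T\setminus\Sigma)}\lesssim[w].\tag{13}$$
For a ribbon, cut $T$ along the plane of the ribbon. Apply Korn's second inequality on half-cylinders of unit length and sum.

For a comb, Korn's inequality in each cell containing a disc gives a rigid field $\zeta_i$ with
$$\|\nabla(w-\zeta_i)\|+c^{-1}\|w-\zeta_i\|\lesssim\|Dw\|,$$
all norms being in $L^2(Q_i\setminus\Sigma)$. Choose $\chi_i\in C_c^\infty(Q_i)$ equal to 1 near the disc, with $|\nabla\chi_i|\lesssim1/c$. Put
$$\tilde w=w-\sum_i\chi_i(w-\zeta_i).$$
This field is rigid near each disc, so it belongs to $H^1(T)$. Moreover $\|\tilde w-w\|_{H^1(T\setminus\Sigma)}\lesssim[w]$. Korn's inequality for $\tilde w$ on the fixed tube $T$ proves (13).

*Step 2: the estimates (11).* The region $c<r<r_0$ contains no blade. Along a radial segment, for $r\in(c,r_0)$,
$$|w(r)|^2\lesssim\int_{r_0/2}^{r_0}|w|^2\,r'dr'+\log\frac{r_0}{c}\int_c^{r_0}|\partial_rw|^2\,r'dr' .$$
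Integrate in $s$, in the angle, and with respect to $r\,dr$. By (13),
$$\int_{T\cap\{c<r<\varrho\}}|w|^2\lesssim\varrho^2\ell\,[w]^2 .$$
The scaled Poincaré and trace inequalities in a cell read
$$\int_{Q_i}|w|^2+c\int_{\Gamma\cap Q_i}|w|^2\lesssim c^2\int_{Q_i\setminus\Sigma}|\nabla w|^2+\int_{Q_i\cap\{r>c\}}|w|^2 .$$
Summing over the cells proves the first estimate in (11), and also
$$\int_{\Gamma\cap T}|w|^2\lesssim c\,\ell\,[w]^2.\tag{14}$$
The second estimate in (11) follows from the first by summing over dyadic ranges of $r$.

*Step 3: the estimate (12).* On the fin, $w\cdot n=\zeta\cdot n$. Each piece has area comparable to $c^2$, and the mean of the affine function $\zeta\cdot n$ over it is $f(\zeta)+s_ig(\zeta)$. Jensen's inequality and (14) give
$$c\sum_{L\le|s_i|\le R}\big(f(\zeta)+s_ig(\zeta)\big)^2\lesssim\ell\,[w]^2 .$$
The points $s_i$ are symmetric about zero, so the cross terms cancel. Since $L\le R/2$, the left side is comparable to that of (12). ∎

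## 5. A flow adapted to the permitted motions

Let $\mathfrak d$ be given by (5). Choose a radius $d\ge4c$ that is bounded by a positive power of $\nu$, and put $\Lambda=\log(d/2c)\ge\log2$. On $I_j=\{L_j-1<|s|<R_j+1\}$ define
$$m_j(s)=d+|s|^{-3}+\begin{cases}0&\text{if }b_j>1,\\ |s|&\text{for a ribbon with }b_j\le\frac13,\\ 1&\text{otherwise.}\end{cases}$$
Put
$$M^2=\sum_j\int_{I_j}m_j^2\,ds,\qquad\bar m=\max_j\sup_{I_j}m_j,\qquad R=\max_jR_j .$$

**Lemma 7.** *There is a linear map $\eta\mapsto z_\eta$ from $\mathfrak d$ to smooth divergence-free fields, supported in the sets $\{r\le d,\ s\in I_j\}$, such that*
$$P_\eta+z_\eta=(n_j\cdot\eta(x))\,n_j\quad\text{near fin }j.\tag{15}$$
*In particular $(P_\eta+z_\eta,\eta)\in\mathcal T$. For $|\eta|\le1$,*
$$|z_\eta|\lesssim m_j(s),\qquad|\nabla z_\eta|\lesssim1+\frac{m_j(s)}{\Lambda(r+c)}\quad\text{near axis }j,\tag{16}$$
$$\|z_\eta\|_{L^2}\lesssim dM,\qquad\|\nabla z_\eta\|_{L^2}^2\lesssim d^2R+\frac{M^2}{\Lambda}\lesssim M^2.\tag{17}$$

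*Proof.* We construct one term for each fin and add them. Drop the index, and set
$$G(x)=(n\cdot\eta(x))\,n-P_\eta(x)\quad\text{in }T.$$
This field is divergence free because $n\cdot(\omega_\eta\times n)=0$. Its first and second derivatives are bounded. Since $\eta\in\mathfrak d$, we have $|G|\lesssim m(s)$ for $r\le d$ and $s\in I$.

Write $x=x(s)+y$ with $y\perp\tau$. Split $G=G_\perp+G_\parallel$ into its parts perpendicular and parallel to $\tau$, and define
$$\Psi(x)=\Big(\int_0^1(G_\perp+tG_\parallel)(x(s)+ty)\,dt\Big)\times y .$$
This is the Poincaré homotopy formula for the closed flux 2-form of $G$ and the retraction $x(s)+ty$ onto the axis. A 2-form pulls back to zero on a line, so $\operatorname{curl}\Psi=G$. The formula gives, for $r\le d$,
$$|\Psi|\lesssim r\,m,\qquad|\nabla\Psi|\lesssim m,\qquad|\nabla^2\Psi|\lesssim1 .$$

Fix a smooth function $h$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Put $\chi(r)=h(\Lambda^{-1}\log(r/2c))$. Then $\chi=1$ for $r\le2c$, $\chi=0$ for $r\ge d$, and
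$$|\nabla^k\chi|\lesssim\Lambda^{-1}(r+c)^{-k},\qquad k=1,2.$$
Take $\theta\in C_c^\infty(I)$ equal to 1 for $L-\frac12\le|s|\le R+\frac12$, with uniformly bounded derivatives. Set
$$z_\eta=\operatorname{curl}(\chi\theta\Psi).$$

Near the fin $z_\eta=G$, which is (15). The product rule gives (16). Terms of size $m$ in $\nabla z_\eta$ are absorbed because $\Lambda(r+c)\le2\Lambda d\lesssim1$ on the support. Finally,
$$\int_0^d\frac{r\,dr}{(r+c)^2}\lesssim\Lambda,$$
and $d^2R\lesssim M^2$ because $m_j\ge d$. This gives (17). ∎

## 6. Proof of Theorems 1 and 2(i)

Let $\eta$ solve (1). Apply Lemma 5 with
$$P=P_{\eta(t)},\qquad z=z_{\eta(t)},\qquad v=P+z.$$
Since $\partial_tz=z_{\dot\eta}$, the bounds (17) also hold for $\partial_tz$.

Put $S=R$ in Theorem 1 and $S=1$ in Theorem 2. In the latter case $\eta$ and $\zeta$ are planar, so the fields $\eta(x)$ and $\zeta(x)$ do not grow along the axis. In both cases, on the sets $\{r\le d,\ s\in I_j\}$,
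$$|v-\eta|\lesssim S,\qquad|\zeta(x)|\lesssim S|\zeta|.\tag{18}$$

Define
$$\begin{aligned}\varepsilon^2={}&\sum_{b_j>1}\frac{\ell}{\nu R_j}+\sum_{b_j>1/3}\frac{\ell}{\nu R_j^3}+\nu\Big(1+d^2R+cRS^2+\frac{M^2}{\Lambda}\Big)\\&+\frac{S^2M^2d^2\ell}{\nu}+\Big(\frac{\bar m\,d\,\ell}{\nu}\Big)^2.\end{aligned}\tag{19}$$
We first prove (6) assuming $\varepsilon\to0$, and then choose $d$. Note that $dM\lesssim\varepsilon$. Put
$$E^2=\|W\|^2+\mathcal A(W,W),\qquad\text{so that}\quad\nu[w]^2\le E^2 .$$
By (11) and (17),
$$S\int_\Omega|\nabla z|\,|w|\lesssim S\,M\,d\,\ell^{1/2}[w]\lesssim\varepsilon E.\tag{20}$$
We estimate the four terms in the bracket of (10).

**The reaction.** The vector $\lambda\in\mathfrak d^\perp$ is a linear combination, with bounded coefficients, of the functionals listed in (5). By (12),
$$|\lambda\cdot\zeta|\lesssim\sum_{b_j>1}|f_j(\zeta)|+\sum_{b_j>1/3}|g_j(\zeta)|\lesssim\varepsilon E .$$

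**The viscous term.** The fins have total area $O(cR)$. By (17) and (18),
$$\mathcal A(\Phi,\Phi)\lesssim\nu\big(1+d^2R+M^2/\Lambda+cRS^2\big)\le\varepsilon^2.\tag{21}$$
Hence $|\mathcal A(\Phi,W)|\lesssim\varepsilon E$ by Cauchy–Schwarz.

**The residual.** We have
$$\mathcal Lv-\mathcal LP=\partial_tz+\omega_\eta\times z+(z\cdot\nabla)P+((v-\eta)\cdot\nabla)z .$$
The first three terms are $O(dM)$ in $L^2$. The last is handled by (18) and (20). Thus
$$\Big|\int_\Omega(\mathcal Lv-\mathcal LP)\cdot w\Big|\lesssim\varepsilon E .$$

**The quadratic term.** We have $P\in L^2$, $\nabla P\in L^\infty$ and $(1+|x|)\nabla P\in L^2$. So the terms of $\mathcal Q$ containing $P$ are $O(\|W\|^2)$. The same holds for the body term and for $\int(\omega_\zeta\times z)\cdot w$. Two terms remain. By (18) and (20),
$$\int_\Omega|\zeta(x)|\,|\nabla z|\,|w|\lesssim\varepsilon E^2 .$$
By (16) and the second estimate in (11),
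$$\int_\Omega|\nabla z|\,|w|^2\lesssim\|W\|^2+\bar m\,d\,\ell\,[w]^2\lesssim\|W\|^2+\varepsilon E^2 .$$

Inserting these bounds in (10) gives
$$\tfrac12\|W(t)\|^2+\int_0^t\mathcal A(W,W)\le\tfrac12\|W_0\|^2+C\int_0^t\big(\varepsilon E+\varepsilon E^2+\|W\|^2\big).$$
For small $\varepsilon$, Young's inequality absorbs $\mathcal A(W,W)$ into the left side. Gronwall's lemma then yields
$$\|W(t)\|^2+\int_0^t\mathcal A(W,W)\le Ce^{Ct}\big(\|W_0\|^2+\varepsilon^2\big).$$
Together with $\|z\|_{L^2}\lesssim\varepsilon$ and (21), this proves (6).

**Parameters for Theorem 1.** Take $d=\nu^\beta$ with $b+1<\beta<a$. Then $\Lambda$ is comparable to $\ell$, $\bar m\lesssim R$, $d^2R\le1$, and
$$\nu M^2\lesssim\nu+\sum_{b_j\le1}\nu^{1-b_j}+\sum_{b_j\le1/3}\nu^{1-3b_j}\lesssim1 .$$
So $\nu M^2/\Lambda=O(1/\ell)$. It is bounded by a positive power of $\nu$ if no $b_j$ equals $\frac13$ or 1.

The two sums in (19) are bounded by positive powers of $\nu$, and so is $\nu cRS^2=\nu^{1+a-3b}$. The last two terms are $O(\nu^{2(\beta-b-1)}\ell^2)$. This proves Theorem 1. ∎

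**Parameters for Theorem 2(i).** Take $d=4c$. Since $L=R/2$ and $R^{-3}\le c$, we have $\bar m\lesssim c$ and $M^2\lesssim c^2R$. With $S=1$, formula (19) gives
$$\varepsilon^2\lesssim\ell\,\nu^{b-1}+\nu+\nu^{1+a-b}+\ell\,\nu^{4a-1-b}+\ell^2\nu^{4a-2}.$$
All exponents are positive. ∎

## 7. Comparison with potential theory

### Proof of Theorem 2(ii)

All body velocities in this proof are planar. By Kelvin's principle, the potential flow $P^\nu_\xi$ around the finned body is the field of least $L^2$ norm among those satisfying
$$\int_\Omega u\cdot\nabla\psi=\int_\Gamma\psi\,\xi\cdot N\qquad\text{for all }\psi\in H^1(\Omega).\tag{22}$$
It is linear in $\xi$ and, by uniqueness, mirror symmetric. The total inertia of the finned body is given by $\mathbb I^\nu\xi\cdot\xi=\mathbb I_B\xi\cdot\xi+\|P^\nu_\xi\|_{L^2}^2$.

Taking $\psi=\varphi_\xi$ shows that every solution $u$ of (22) satisfies $u-P_\xi\perp P_\xi$ in $L^2$. Therefore
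$$\mathbb I^\nu\xi\cdot\xi=\mathbb I\xi\cdot\xi+G_\nu(\xi),\qquad G_\nu(\xi):=\|P^\nu_\xi-P_\xi\|_{L^2}^2 .$$
If $V_2=0$, the competitor $P_\xi+z_\xi$ gives
$$G_\nu(\xi)\le\|z_\xi\|_{L^2}^2\lesssim c^4R\,|\xi|^2\longrightarrow0.\tag{23}$$

For a lower bound, take
$$\psi=c\,h_1(x_1/c)\,h_1(x_2/c)\,h_2(x_3/R)\,\mathbf 1_{\{x_2>0\}}.$$
Here $h_1\in C_c^\infty(-1,1)$ is even and nonnegative with $h_1(0)=1$, and $h_2\in C_c^\infty(0.6,0.9)$ is nonnegative and nonzero. This function jumps only across the ribbon, so it belongs to $H^1(\Omega)$. The right side of (22) has modulus comparable to $c^2R|V_2|$, while $\|\nabla\psi\|_{L^2}^2\lesssim c^2R$. Hence
$$\mathbb I^\nu\xi\cdot\xi\ge\|P^\nu_\xi\|_{L^2}^2\gtrsim c^2R\,V_2^2,\qquad c^2R=\nu^{2a-b}\to\infty.\tag{24}$$

Fix a planar $\mu$ and put $\mathcal J(\xi)=\frac12\mathbb I\xi\cdot\xi-\mu\cdot\xi$. Let $\xi^*=H\mu$ be the minimizer of $\mathcal J$ on $\{V_2=0\}$. The velocity $\xi^\nu=(\mathbb I^\nu)^{-1}\mu$ minimizes $\mathcal J+\frac12G_\nu$, so (23) gives
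$$\mathcal J(\xi^\nu)+\tfrac12G_\nu(\xi^\nu)\le\mathcal J(\xi^*)+o(1).$$
Thus $\xi^\nu$ and $G_\nu(\xi^\nu)$ are bounded. By (24), every limit point of $\xi^\nu$ has $V_2=0$. The displayed inequality now forces
$$\xi^\nu\to\xi^*,\qquad G_\nu(\xi^\nu)\to0.\tag{25}$$

In particular $(\mathbb I^\nu)^{-1}\to H$ on planar momenta. Solutions of Kirchhoff's equations $\dot\mu=\operatorname{ad}^*_{(\mathbb I^\nu)^{-1}\mu}\mu$ therefore converge to those of $\dot\mu=\operatorname{ad}^*_{H\mu}\mu$. This is the vakonomic system. Its solutions are global because it conserves $\mu\cdot H\mu$ and $|p|$.

On the other hand, take $\mu=\mu_0$. By (25), the datum $U_0=(P^\nu_{\xi^\nu},\xi^\nu)$ converges in $\mathcal H$ to $(P_{\xi^*},\xi^*)$. Part (i) gives convergence of the Leray solutions to the solution of (7) with $\eta(0)=\xi^*$.

Suppose the two limiting velocities agree. Then so do $k$ and $p_1$. By conservation of energy, $(\omega,V_1)$ never vanishes, so the first two equations of (7) force the two functions $p_2$ to agree. At $t=0$ this says $\mu_0=\mathbb I\eta(0)$, and the third equation gives $\lambda\equiv0$. ∎

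### The span must diverge

No arrangement of blades in a bounded region can produce a limit of the type (6) with a nonzero reaction.

**Proposition 8.** *For each $\nu$, let $\Sigma$ be any finite union of disjoint closed rectangles and discs in $\Omega_0$, all contained in a fixed ball. Suppose that Leray solutions with bounded data converge in $L^\infty(0,T;\mathcal H)$, as $\nu\to0$, to $(P_\eta,\eta)$ with $\eta$ continuous. Then $\mathbb I\dot\eta=\operatorname{ad}^*_\eta\mathbb I\eta$.*

*Proof.* Given $\zeta\in\mathbb R^6$, choose a compactly supported smooth divergence-free field $v$ equal to $\zeta(x)$ on a ball containing $K$ and all the blades. Then $\Phi=(v,\zeta)$ belongs to $\mathcal T$ for every $\nu$, and $\mathcal A(\Phi,\Phi)=O(\nu)$. By (4), the viscous term in (3) tends to zero. The other terms converge.

In the limit, $((P_\eta,\eta),\Phi)=\mathbb I\eta\cdot\zeta$. Integration by parts and (9), applied to a constant path, give $\mathcal B((P_\eta,\eta),\Phi)=\operatorname{ad}^*_\eta\mathbb I\eta\cdot\zeta$. Since $\zeta$ is arbitrary, the claim follows. ∎

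## 8. Proof of Theorem 3

We use one external result, about the classical Lorenz equations
$$\dot X=10(Y-X),\qquad\dot Y=28X-Y-XZ,\qquad\dot Z=XY-\tfrac83Z.\tag{26}$$

**Theorem** (Tucker [T], computer assisted, combined with Morales, Pacifico and Pujals [MPP]; see [AM, §2]). *There is a bounded open set $O\subset\mathbb R^3$ with the following property. For every smooth vector field sufficiently $C^1$-close to (26) near $\overline O$, the maximal invariant set in $O$ is a nontrivial transitive singular hyperbolic attractor containing an equilibrium.*

Singular hyperbolic means that the equilibria are hyperbolic and that there is a dominated splitting into a uniformly contracted line field and an area-expanded plane field.

It is known that (26) describes a gyrostat with external forcing and damping [G]. We show that the constraint supplies both without breaking conservation of energy. The forward motion acts as an energy reservoir, an offset centre of mass gives the damping, and the anisotropy of $\mathcal M$ gives the forcing.

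**Choice of the body.** Choose a unit vector $e$ that is not an eigenvector of $\mathcal M$. Choose a right-handed orthonormal frame and $\kappa>0$ such that
$$e=\tfrac1{\sqrt2}(1,1,0),\qquad\kappa\,\mathcal Me\times e=\big(0,0,\tfrac{432}5\big).$$
Set
$$q=\sqrt2\,\big(1,\tfrac53,0\big),\qquad J=\operatorname{diag}\big(\tfrac16,1,1\big).$$

Fix a sufficiently large $m_0$. For every $\delta\in(0,1)$ there is a positive density on $K$ with mass $m_0$, first moment $\delta q$, and inertia matrix $J$ about the origin. Indeed, the required matrix of second moments is $\operatorname{diag}(\frac{11}{12},\frac1{12},\frac1{12})$, which is positive definite. Put a small constant density on $K$. The remaining mass must then have centre $O(1/m_0)$ and a positive definite covariance of size $O(1/m_0)$. A homogeneous ellipsoid with these moments lies inside $K$.

Multiply this density by $(\kappa\delta^2)^{-1}$. This defines the body.

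**The limit $\delta\to0$.** Multiplying $\mathbb I$ by a positive constant does not change the solutions $\eta$ of (1). We work with $\kappa\delta^2\mathbb I$. Write $\mathcal I,\mathcal K,\mathcal M$ for the blocks of $\mathbb I_F$. The momenta are
$$k=J\omega+\delta\,q\times V+\kappa\delta^2(\mathcal I\omega+\mathcal KV),$$
$$p=m_0V+\delta\,\omega\times q+\kappa\delta^2(\mathcal K^T\omega+\mathcal MV).$$
On $\mathfrak d=\{V\parallel e\}$, equation (1) is
$$\dot k=k\times\omega+p\times V,\qquad e\cdot\dot p=e\cdot(p\times\omega).$$

Put $V=he/\delta$ with $h\in\mathbb R$. Then
$$\begin{aligned}
k&=J\omega+h\,q\times e+O(\delta),\\
p\times V&=h\,(\omega\times q)\times e+\kappa h^2\,\mathcal Me\times e+O(\delta),\\
\delta\,e\cdot p&=m_0h+O(\delta^2),\\
\delta\,e\cdot(p\times\omega)&=O(\delta^2).
\end{aligned}$$
All remainders are polynomials in $(\omega,h,\delta)$. The linear map $(\omega,h)\mapsto(k,\delta\,e\cdot p)$ is invertible at $\delta=0$. Hence the vector field in the variables $(\omega,h)$ extends smoothly to $\delta=0$, where $\dot h=0$.

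The rescaled energy
$$\delta^2(k\cdot\omega+p\cdot V)=m_0h^2+O(\delta^2)$$
is conserved. Over any fixed ball in $\omega$-space, its level $m_0$ contains a smooth graph $h=1+O(\delta^2)$. Note that
$$(q\times e)\times\omega+(\omega\times q)\times e=(q\cdot\omega)e-(q\cdot e)\omega .$$
So, in the coordinate $\omega$, the vector field on this graph converges in $C^1$ to
$$J\dot\omega=J\omega\times\omega+(q\cdot\omega)e-(q\cdot e)\omega+\kappa\,\mathcal Me\times e .$$
With our choices this reads
$$\dot\omega_1=10(\omega_2-\omega_1),\qquad\dot\omega_2=\tfrac56\omega_1\omega_3+\omega_1-\omega_2,\qquad\dot\omega_3=-\tfrac56\omega_1\omega_2-\tfrac83\omega_3+\tfrac{432}5 .$$
The substitution
$$X=\tfrac56\omega_1,\qquad Y=\tfrac56\omega_2,\qquad Z=27-\tfrac56\omega_3$$
turns these equations into exactly (26).

Take the ball large enough to contain $\overline O$ in these coordinates, and fix $\delta>0$ small. The quoted theorem gives the attractor on this energy level. Equation (1) is homogeneous and quadratic, so all positive energy levels carry the same flow up to a dilation and a constant rescaling of time. Finally, the energy level and the vector field on it depend smoothly on $\mathbb I$. The attractor therefore persists for all nearby inertia tensors. ∎
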